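\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\em #1.} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\rH}{{\rm H}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\comp}[1]{\widehat{{#1}^{\times}}}
\newcommand{\pair}[2]{\langle #1,\, #2\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
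\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\pagestyle{plain}
\title{$2$-Nilpotent Birational Section Conjecture over $p$-adic Fields and Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $2$-nilpotent birational section conjecture over $p$-adic fields and over finitely generated transcendental extensions of sub-$p$-adic fields: a section of the geometrically abelian pro-$p$ Galois group of a function field comes from a rational valuation exactly when it lifts to the geometrically $2$-nilpotent quotient. This holds in all dimensions, and covers every finitely generated base field of characteristic $0$ which is not a number field. The method also shows that over any sub-$p$-adic field, the geometrically $2$-nilpotent pro-$p$ Galois groups of function fields determine the embeddings between them.
\end{abstract}
\maketitle

{\parskip=8pt

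\section{Introduction}

The birational form of Grothendieck's section conjecture predicts that the rational points of a variety over an arithmetic field can be read from the absolute Galois group of its function field. Let $k$ be a field of characteristic $0$ and let $K$ be a regular extension of $k$, for example the function field of a geometrically integral variety $X$. There is an exact sequence of absolute Galois groups
\begin{equation}\label{full} 1\to G_{K\kbar}\to G_K\to G_k\to 1.\end{equation}
Call a valuation of $K$ {\em rational} if it is trivial on $k$ and has residue field $k$. For $X$ smooth and proper, the centers of the rational valuations of $k(X)$ are the points of $X(k)$. The decomposition group of a rational valuation is a split extension of $G_k$, so it supplies sections of \eqref{full}. The conjecture is that there are no others.

Fix a prime $p$. Let $\pi$ be the maximal pro-$p$ quotient of $G_{K\kbar}$, let $\pi=[\pi]_1\supset[\pi]_2\supset\cdots$ be its lower central series, and write $\pi^{\ab}=\pi/[\pi]_2$. Pushing out \eqref{full} gives
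\begin{equation}\label{nil} 1\to \pi/[\pi]_n\to \Pi_n(K/k)\to G_k\to 1.\end{equation}
A section of \eqref{nil} {\em lies over} a valuation $v$ if its image is contained in a decomposition group of $v$. Conjugacy will mean conjugacy under $\pi$. A {\em $p$-adic field} is a finite extension of $\Q_p$, and a {\em sub-$p$-adic field} is a subfield of a finitely generated extension of $\Q_p$. Finitely generated fields of characteristic $0$ are sub-$p$-adic for every $p$.

For curves over $\R$, Wickelgren \cite[Corollary 1.2]{Wickelgren} showed that the sections for $n=2$ which lift to $n=3$ are those coming from real points. This paper proves the same statement over $p$-adic fields and function fields, in any dimension.

\tpoint{Theorem}\label{main}{\em Let $k$ be a $p$-adic field, or a finitely generated transcendental extension of a sub-$p$-adic field. Let $K$ be a regular extension of $k$. A section of
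$$1\to \pi/[\pi]_2\to \Pi_2(K/k)\to G_k\to 1$$
lifts to a section of
$$1\to \pi/[\pi]_3\to \Pi_3(K/k)\to G_k\to 1$$
if and only if it lies over a rational valuation of $K$. This valuation is unique.}

In particular, a smooth, proper, geometrically connected variety $X$ over such a field has a rational point if and only if $\Pi_3(k(X)/k)\to G_k$ splits. The lifting condition cannot be omitted, and the theorem implies the conjecture for the full sequence \eqref{full} over the same fields (Remark \ref{remarks}). We do not know whether it holds over number fields.

Put $\comp{k}=\varprojlim_m k^\times/k^{\times p^m}$. For a smooth curve $X$, let $X(k)^{\wedge}$ be the set of pairs consisting of a point $x\in X(k)$ and a $k^\times$-equivariant map from the non-zero cotangent vectors at $x$ to $\comp{k}$. For $k=\R$ and $p=2$ this is the set $X(\R)^{\pm}$ of \cite{Wickelgren}.

\tpoint{Corollary}\label{curves}{\em Let $k$ be as in Theorem \ref{main} and let $X$ be a smooth, proper, geometrically connected curve over $k$. Then $X(k)^{\wedge}$ is in natural bijection with the conjugacy classes of sections of $\Pi_2(k(X)/k)\to G_k$ which lift to $\Pi_3(k(X)/k)$.}

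Over a $p$-adic field containing $\mu_p$, mod $p$ information is enough. For a profinite group $G$, let $G^{(1)}=G$ and let $G^{(n+1)}$ be the closure of $(G^{(n)})^p[G^{(n)},G]$.

\tpoint{Theorem}\label{modp}{\em Let $k$ be a $p$-adic field containing $\mu_p$ and let $K/k$ be regular. Let $s:G_k\to G_K/G_K^{(2)}$ be a homomorphism over $G_k/G_k^{(2)}$ which lifts to $G_K/G_K^{(3)}$. Then the image of $s$ lies in the decomposition group of a unique rational valuation of $K$.}

The same arguments give a $2$-nilpotent Hom-form of the birational anabelian conjecture. Here number fields are allowed.

\tpoint{Theorem}\label{hom}{\em Let $k$ be a sub-$p$-adic field, and let $K$ and $L$ be finitely generated regular extensions of $k$. The natural map is a bijection from the $k$-embeddings $K\to L$ to the conjugacy classes of open homomorphisms $\Pi_2(L/k)\to\Pi_2(K/k)$ over $G_k$ which lift to homomorphisms $\Pi_3(L/k)\to\Pi_3(K/k)$. In particular, $K/k$ is determined by $\Pi_3(K/k)\to G_k$.}

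Here is an outline of the proofs. By Kummer theory, a section of $\Pi_2$ assigns to each $f\in K^\times$ a ``value'' $\varphi(f)\in\comp{k}$ (\S\ref{abelian}). If the section lifts to $\Pi_3$, then $\varphi(f)\cup\varphi(1-f)=0$ (\S\ref{obstruction}). For fixed $f$, the function $h(a)=\varphi(f-a)$ therefore satisfies
$$\frac{h(a)}{b-a}\cup\frac{h(b)}{a-b}=0.$$
Over a $p$-adic field we solve this functional equation: either $h$ is constant or $h(a)=x-a$ (\S\ref{padic}). The argument is elementary, and rests on the way the wild Hilbert symbol pairs the unit filtration with itself. The map $f\mapsto x$ is then a place.

Over the function field of a $p$-adic curve $C$, specializing at each point $P$ produces a point $x(P)$ of $\proj^1$, and one must show that $P\mapsto x(P)$ is algebraic. The difficulty is that $h(a)$ lies in a completion, so it may have infinitely many zeros and poles, with multiplicities in $\Z_p$. In \S\ref{algebraicity} we extend $x$ to part of the Berkovich curve of $C$. L\"uroth's theorem shows that its fibers over points of type $2$ are finite. Counting such a fiber shows that the degree of $x$, at first only a $p$-adic number, is a positive integer which bounds all the multiplicities. Theorems \ref{main} and \ref{hom} follow by descent (\S\ref{functionfields}).

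{\bf Relation to other work:} The obstruction to lifting from $n=2$ to $n=3$ was introduced by Ellenberg \cite{Ellenberg}. Over $p$-adic fields, the birational section conjecture for \eqref{full} is due to Koenigsmann \cite{Koenigsmann} for curves and to Stix \cite{Stix} in higher dimension. Pop proved it for sections which lift to the $\Z/p$-metabelian quotient, for curves in \cite{Pop10} and for varieties with $p>2$ in \cite{Pop17}; see also \cite{KS} for $\Q_2$. The group $G_K/G_K^{(3)}$ is a quotient of Pop's metabelian group, so Theorem \ref{modp} weakens his lifting hypothesis, and it removes the restriction on $p$. Over finitely generated fields, Sa\"idi and Tyler \cite{ST} reduced the conjecture for \eqref{full} to number fields. Bresciani \cite{Bresciani} proved it for sections which extend over $k(t)$, and Pop \cite{Pop26} gave an abelian-by-central version of that result. Theorem \ref{main} assumes no such extension. For the fundamental group of a proper hyperbolic curve, a proof of the $p$-adic section conjecture has been announced \cite{OAIsection}, but the geometrically pro-$p$ and metabelian versions fail \cite{Hoshi} \cite{Saidi}.

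With all of $\pi$ in place of its nilpotent quotients, Theorem \ref{hom} is due to Corry and Pop \cite{CP}, building on Mochizuki's theorem \cite{Mochizuki}, which uses $p$-adic Hodge theory. Our proof does not use these results, but it borrows from \cite{Mochizuki} the ideas of specializing to a $p$-adic field and of working at the generic point of a special fiber. The use of the Steinberg relation to extract valuations from $2$-nilpotent Galois groups is familiar from Bogomolov's program, which concerns function fields of dimension at least $2$ over algebraically closed fields; see \cite{BT} \cite{OAIbp}. The first step of Lemma \ref{hilbert} resembles an orthogonal splitting argument in Pstr\k{a}gowski's proof of the elementary type conjecture \cite[Proposition 2.10]{Pstragowski}.

\section{Abelian approximation}\label{abelian}

We describe homomorphisms to $\Pi_2(K/k)$ by Kummer theory.

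Let $F$ be a sub-$p$-adic field, so $\comp{F}=\rH^1(G_F,\Z_p(1))$. We use three standard facts.
\begin{itemize}
\item[(F1)] $F$ contains finitely many roots of unity, and the kernel of $F^\times\to\comp{F}$ consists of roots of unity.
\item[(F2)] No open subgroup of $G_F$ has non-zero invariants in $\Z_p(1)$. By inflation-restriction, the union $J(F)$ of the groups $\comp{F'}$, for $F'/F$ finite, is a $G_F$-module with $J(F)^{G_{F'}}=\comp{F'}$.
\item[(F3)] Let $Y$ be a smooth, proper, geometrically connected variety over $F$. An element of $\comp{F(Y)}$ has an order in $\Z_p$ along each prime divisor, and for each $m$ almost all of these orders are divisible by $p^m$. If they all vanish, the element lies in $\comp{F}$, because $\Pic Y$ has finite torsion subgroup.
\end{itemize}
We use the same letter for an element of $\Fbar^\times$ and its image in $J(F)$.

Let $E$ be a field of characteristic $0$ and $\varphi:E^\times\to J(F)$ a homomorphism. Say that a place $\rho:E\to\Fbar\cup\{\infty\}$ {\em induces} $\varphi$ if $\varphi(f)=\rho(f)$ for every unit $f$ of $\rho$. There is at most one such place. Indeed, by (F1) a point $x\in\proj^1(\Fbar)$ is determined by the images in $J(F)$ of the numbers $(x-a)/(x-b)$, for $a,b$ in any cofinite subset of $\Q$, and for $x=\rho(f)$ these are $\varphi((f-a)/(f-b))$.

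Now let $k\subset F$, let $K/k$ be regular, and let $s:G_F\to\Pi_2(K/k)$ be a homomorphism over $G_k$. If $f\in(K\kbar)^\times$ is fixed by an open subgroup $G_{F'}$, then $G_{F'}$ acts through $s$ on the $\Z_p(1)$-torsor of compatible systems of $p$-power roots of $f$. Let $\varphi_s(f)\in\comp{F'}$ be the class of this torsor. We obtain a $G_F$-equivariant homomorphism
$$\varphi_s:(K\kbar)^\times\to J(F)$$
extending the natural map on $\kbar^\times$.

\tpoint{Proposition}\label{kummer}{\em The map $\varphi_s$ determines $s$ up to conjugacy. If $F=k$, then $s$ lies over a rational valuation $v$ if and only if the place $K\kbar\to\kbar\cup\{\infty\}$ of $v$ induces $\varphi_s$. In this case $v$ is unique, and $s$ lifts to $\Pi_3(K/k)$.}

\begin{proof}
Let $U\subset (K\kbar)^\times$ be a $G_F$-stable subgroup with torsion-free quotient, and suppose $\varphi_s=\varphi_{s'}$ on $U$. The difference $c(\sigma)=s'(\sigma)s(\sigma)^{-1}$ is a cocycle with values in $\pi^{\ab}=\Hom((K\kbar)^\times,\Z_p(1))$. We claim that after conjugating $s'$, every $c(\sigma)$ annihilates $U$.

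For $f\in U$, there is by (F2) a unique $z(f)\in\Z_p(1)$ with $c(\sigma)(f)=\sigma z(f)-z(f)$ for all $\sigma$ in some open subgroup. The map $z$ is a homomorphism, and it extends to $(K\kbar)^\times$ because $\operatorname{Ext}^1(A,\Z_p)=0$ for torsion-free $A$. After conjugating, we may assume $z=0$. Given $f\in U$, choose an open normal subgroup $N$ such that $\nu f'=f'$ and $c(\nu)(f')=0$ for all $\nu\in N$ and all conjugates $f'$ of $f$. Expanding $c(\nu\sigma)=c(\sigma\cdot\sigma^{-1}\nu\sigma)$ shows that $c(\sigma)(f)$ is $N$-invariant, hence $0$. This proves the claim, and $U=(K\kbar)^\times$ gives the first assertion.

Let $v$ be rational, with value group $\Gamma$ and unit group $U\subset(K\kbar)^\times$. For $n=2,3$, a decomposition group $D_n\subset\Pi_n$ is a split extension of $G_k$ by $\Hom(\Gamma,\Z_p(1))$, and the latter group embeds in $\pi^{\ab}$ as the annihilator of $U$. Thus $D_3\to D_2$ is an isomorphism, and sections lying over $v$ lift. For such a section, reduction identifies the roots of $f\in U$ equivariantly with the roots of its residue, so the place of $v$ induces $\varphi_s$. The converse follows from the claim, by comparison with a section of $D_2$.
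\end{proof}

\section{$2$-nilpotent obstruction}\label{obstruction}

For $y,z\in\comp{F'}$, write $\{y,z\}=0$ if $y\cup z$ vanishes in $\rH^2(G_{F'},\mu_{p^m}^{\otimes2})$ for every $m$. The next proposition is the only use we make of a lift to $\Pi_3$. It is a form of the computation of Ellenberg's obstruction for $\proj^1-\{0,1,\infty\}$; compare \cite{Wickelgren3}.

\tpoint{Proposition}\label{steinberg}{\em Suppose $s:G_F\to\Pi_2(K/k)$ lifts to $\Pi_3(K/k)$. If $f\in K\kbar-\{0,1\}$ is fixed by $G_{F'}$, then $\{\varphi_s(f),\varphi_s(1-f)\}=0$ over $F'$.}

\begin{proof}
Write $K(f)=Kk'$ with $k'/k$ finite. Let $\chi,\chi'$ be Kummer cocycles of $f$ and $1-f$ on $G_{Kk'}$, with values in $\mu_{p^m}$. By the Steinberg relation, there is a cochain $z$ with
$$z(\sigma\tau)=z(\sigma)+\sigma z(\tau)+\chi(\sigma)\otimes\sigma\chi'(\tau).$$
On $G_{K\kbar}$ the triple $(\chi,\chi',z)$ is a homomorphism to the Heisenberg group over $\Z/p^m$, so it vanishes on the kernel of $G_{K\kbar}\to\pi/[\pi]_3$. By the displayed formula, $z$ factors through $\Pi_3(Kk'/k')$. Pull it back by the lift of $s$.
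\end{proof}

Define a {\em Steinberg map} over $F$ to consist of a field $E\supset\Qbar$, a discrete action of $G_F$ on $E$ extending its action on $\Qbar$, and an equivariant homomorphism $\varphi:E^\times\to J(F)$ which is the natural map on $\Qbar^\times$ and satisfies the conclusion of Proposition \ref{steinberg}. Define a {\em Steinberg family} over $F$ to be an equivariant function $h:\Qbar\to J(F)$ such that
\begin{equation}\label{family}\Big\{\frac{h(a)}{b-a},\frac{h(b)}{a-b}\Big\}=0\quad\text{over }F(a,b),\text{ for all }a\neq b.\end{equation}
If $\varphi$ is a Steinberg map and $f\in E$ is fixed by $G_{F'}$, then
$$h_f(a)=\varphi(f-a)$$
is a Steinberg family over $F'$, with the convention $\varphi(0)=1$. Both notions pull back along any homomorphism $G_{F_1}\to G_F$ compatible with the actions on $\Qbar$, in particular along field embeddings.

For $R=\gamma\prod(T-a)^{m_a}$ in $\Qbar(T)^\times$, put $h[R]=\gamma\prod h(a)^{m_a}$. Say that $x\in\proj^1(F)$ is the {\em center} of $h$ if $h[R]=R(x)$ for all $R$ with no zero or pole at $x$. For $x\neq\infty$ this means $h(a)=x-a$ for all $a\ne x$, and for $x=\infty$ it means that $h$ is constant. By (F1), there is at most one center.

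\section{Birational $2$-nilpotent $p$-adic section conjecture}\label{padic}

\tpoint{Proposition}\label{local}{\em Let $F$ be a $p$-adic field. Every Steinberg family over $F$ has a center. Every Steinberg map $\varphi:E^\times\to J(F)$ is induced by an equivariant place, which sends $f$ to the center of $h_f$.}

Together with Propositions \ref{kummer} and \ref{steinberg}, this proves Theorem \ref{main} for $p$-adic $k$: the place inducing $\varphi_s$ is the identity on $\kbar$, and it takes $K$ to $k\cup\{\infty\}$ because it is equivariant.

We first prove two lemmas modulo $p$. In them, $F$ is a $p$-adic field containing $\mu_p$, with ring of integers $\cO$, maximal ideal $\m=(\varpi)$, and ramification index $e$. Write $V=F^\times/F^{\times p}$ additively, let $[y]$ be the class of $y$, and let $\pair{-}{-}:V\times V\to\Z/p$ be the Hilbert symbol, which is perfect and antisymmetric. Put $N=pe/(p-1)$, a positive multiple of $p$. Let $U^i\subset V$ be the image of $1+\m^i$, so that $U^1$ is the image of $\cO^\times$. We use the following classical facts.
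\begin{itemize}
\item[(H1)] $(U^i)^\perp=U^{N+1-i}$ for $1\le i\le N$ \cite[XV]{Serre} \cite{Dalawat}.
\item[(H2)] A bilinear form $V\times V\to\Z/p$ vanishing on all pairs $([y],[1-y])$ is a multiple of the Hilbert symbol. This is Moore's theorem \cite[Theorem A.14]{Milnor}.
\end{itemize}

\tpoint{Lemma}\label{hilbert}{\em Let $S\subset F$ be dense, and let $h:S\to V$ satisfy
$$\pair{h(a)-[b-a]}{h(b)-[a-b]}=0$$
for all $a\neq b$. Then either $h$ is constant, or there is $x\in F$ with $h(a)=[x-a]$ for all $a\ne x$.}

We again call $\infty$, respectively $x$, the center of $h$. It is determined by the restriction of $h$ to any dense subset, since $[x-a]$ takes every value near $x$ and is locally constant elsewhere.

\begin{proof}
Since $\pair{[y]}{[-y]}=0$, the hypothesis is equivalent to
\begin{equation}\label{rel}\pair{h(b)-h(a)}{h(a)-[b-a]}=0.\end{equation}
Extend $h$ to $F$ by giving each new point a value which $h$ takes in every neighborhood of that point. As $[b-a]$ is locally constant for $a\neq b$, the relation \eqref{rel} persists. So assume $S=F$.

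{\em Step 1: if $h$ is not locally constant at $x$, then $h(b)=[x-b]$ for all $b\neq x$.} Translate so that $x=0$. Let $W$ be the set of values taken by $h$ in every neighborhood of $0$, and let $D\neq0$ be the span of the differences of elements of $W$. For $b\neq0$ put $\delta(b)=h(b)-[-b]$. By \eqref{rel}, $\pair{w-h(b)}{\delta(b)}=0$ for all $w\in W$, so $\delta(b)\in D^\perp$. For small $b$ we have $h(b)\in W$, while $[-b]$ takes every value. Hence $V=D+D^\perp$, and the sum is direct by counting. Let $\pr:V\to D$ be the projection.

Take $y\ne0,1$, a small $a\neq0$, and $b=ya$. Then $h(b)-h(a)$ lies in $D$, so it equals $\pr[y]$. Also $h(a)-[b-a]=\delta(a)-[1-y]$. Thus \eqref{rel} gives $\pair{\pr[y]}{[1-y]}=0$. By (H2), $\pr$ is a scalar. So $D=V$ and $\delta=0$.

{\em Step 2: if $h$ is locally constant, then it is constant.} Suppose not. Let $r(a)$ be the largest integer such that $h$ is not constant on $a+\m^{r(a)}$. There is an $a$ with $r(b)\le r(a)$ for all $b\in a+\m^{r(a)-N}$. Otherwise we could construct a Cauchy sequence $a_n$ with $r(a_n)\to\infty$, and $h$ would not be locally constant at its limit. Rescale as in Brody's lemma: replace $h$ by $y\mapsto h(a+cy)-[c]$ with $c=\varpi^{r(a)-N}$, which preserves \eqref{rel}. Now $h$ is constant on each coset of $\m^{N+1}$ in $\cO$, but not on $\m^N$.

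Suppose $a,b\in\cO$ and $b-a$ has valuation $i$, with $1\le i\le N$. Moving $b$ within $b+\m^{N+1}$ fixes $h(b)$ and moves $[b-a]$ through a coset of $U^{N+1-i}$. By \eqref{rel} and (H1),
\begin{equation}\label{lip} h(b)-h(a)\in U^i.\end{equation}

Put $A=h(0)$, and choose $\epsilon$ of valuation $N$ with $\alpha=h(\epsilon)-A\neq0$. Then $\alpha\in U^N$, so $\alpha^\perp=U^1$. The relation \eqref{rel} for $(0,\epsilon)$ gives $A-[\epsilon]\in U^1$. As $p$ divides $N$, we get $A\in U^1$. For a unit $b$, moving $b$ within $b+\m^N$ changes $h(b)$ by an element of $U^N$, which is orthogonal to $A-[b]\in U^1$. So \eqref{rel} for $(0,b)$ shows that $h(b)-A$ is orthogonal to $U^N$. Together with \eqref{lip}, this gives
$$h(\cO)\subset U^1.$$

Put $\beta=h(\varpi)-A\in U^1$. The relations for $(0,\varpi)$ and $(\epsilon,\varpi)$ are
$$\pair{\beta}{A-[\varpi]}=0,\qquad \pair{\beta-\alpha}{A+\alpha-[\varpi-\epsilon]}=0.$$
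Since $\alpha$ is orthogonal to $U^1$, they give $\pair{\beta}{[1-\epsilon/\varpi]}=\pair{\alpha}{[\varpi]}\neq0$. So $\beta$ is not orthogonal to $U^{N-1}$, that is, $\beta\notin U^2$.

Therefore $\beta=[1-\varpi/b_0]$ for a unit $b_0$. For $b\in b_0+\m^{N-1}$, the class $\beta-[1-\varpi/b]$ lies in $U^N$, so $h(\varpi)-[b-\varpi]\equiv A-[b]$ modulo $U^N$. As $h(\cO)\subset U^1$, the relations for $(0,b)$ and $(\varpi,b)$ become
$$\pair{h(b)-A}{A-[b]}=0,\qquad\pair{h(b)-A-\beta}{A-[b]}=0.$$
Hence $\pair{\beta}{A-[b]}=0$ for all such $b$, and $\beta$ is orthogonal to $U^{N-1}$. This is a contradiction.
\end{proof}

\tpoint{Lemma}\label{place}{\em Let $S$ be a dense subfield of $F$ and let $E$ be an extension of $S$. Let $\varphi:E^\times\to V$ be a homomorphism with $\varphi(a)=[a]$ for $a\in S^\times$ and $\pair{\varphi(f)}{\varphi(1-f)}=0$ for $f\neq0,1$. Let $\rho(f)$ be the center of $a\mapsto\varphi(f-a)$. Then $\rho:E\to F\cup\{\infty\}$ is a place, and $\varphi(f)=[\rho(f)]$ for every unit $f$ of $\rho$.}

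\begin{proof}
The center exists by Lemma \ref{hilbert}, and $a=0$ gives the last assertion. Clearly $\rho(c)=c$ and $\rho(cf)=c\rho(f)$ for $c\in S^\times$. The identity
$$\varphi(1/f-a)=\varphi(f-1/a)+[-a]-\varphi(f)$$
shows that $\rho(1/f)=1/\rho(f)$, including when $\rho(f)$ is $0$ or $\infty$.

Suppose $\rho(f)$ and $\rho(g)$ are finite. Take $c\in S$ with $c\neq f+g$ and $z=\rho(f)+\rho(g)-c\neq0$, and put $\theta=[z]-\varphi(f+g-c)$. Apply the hypothesis to $(f-a)/(f+g-c)$. With $y=(\rho(f)-a)/z$, we get for almost all $a\in S$
$$0=\pair{[y]+\theta}{[1-y]+\theta}=\pair{\theta}{[(1-y)/y]+\theta}.$$
The class $[(1-y)/y]$ takes every value, so $\theta=0$. Thus $\rho(f+g)=\rho(f)+\rho(g)$.

The identity $1/(f^2+f)=1/f-1/(f+1)$ now gives $\rho(f^2)=\rho(f)^2$ when $\rho(f)\neq0,-1,\infty$. Replacing $f$ by $f+2$ handles the values $0$ and $-1$. By polarization, $\rho$ is multiplicative where it is finite.
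\end{proof}

\begin{proof}[Proof of Theorem \ref{modp}]
Pulling back Kummer characters by $s$ gives $\varphi:K^\times\to k^\times/k^{\times p}$. In the proof of Proposition \ref{steinberg} with $m=1$, the triple $(\chi,\chi',z)$ is now a homomorphism on all of $G_K$, and it vanishes on $G_K^{(3)}$. So Lemma \ref{place} applies with $S=F=k$. It gives a rational valuation $v$ with $\varphi(1+\m_v)=0$. This condition determines $v$, since it forces the residue of $f$ to be the center of $a\mapsto\varphi(f-a)$. Finally, the decomposition group of $v$ in $G_K/G_K^{(2)}=\Hom(K^\times,\mu_p)$ is the annihilator of $1+\m_v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $F'$ be a finite Galois extension of $F$ containing $\mu_{2p}$, and put $F_m=F'(\mu_{p^m})$ for $m\geq 1$. The field $S_m=\Qbar\cap F_m$ is dense in $F_m$. Lemma \ref{hilbert}, applied to $h$ on $S_m$ modulo $p$th powers in $F_m$, gives a center $x_m$. By uniqueness and equivariance, $x_m\in\proj^1(F)$. We improve the congruence using the Hilbert symbol $(-,-)$ of order $p^m$ on $F_m$.

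If $x_m\neq\infty$, write $h(a)=(x_m-a)\delta(a)$ for $a\neq x_m$, so each $\delta(a)$ is a $p$th power. For $b\in S_m-\{x_m\}$ close to $x_m$, the number $(x_m-a)/(b-a)$ is a $p^m$th power, and \eqref{family} reads
$$\Big(\delta(a),\ \frac{x_m-b}{a-b}\,\delta(b)\Big)=1.$$
The second entries represent every class modulo $p$th powers, so they generate $F_m^\times/F_m^{\times p^m}$. Hence $\delta(a)$ is a $p^m$th power. If $x_m=\infty$, comparing \eqref{family} for $(a,b)$ and $(a',b)$ with $b$ large gives $(h(a)/h(a'),-h(b)/b)=1$. In the same way, $h(a)/h(a')$ is a $p^m$th power.

Since $\mu_{2p}\subset F'$, the map $F'^\times/F'^{\times p^m}\to F_m^\times/F_m^{\times p^m}$ is injective \cite[\S9.1]{NSW}. So for $a,a'\in S_1$ these congruences hold in $F'$. Therefore $x_m=x_1$ for all $m$, and the equations defining a center hold exactly on $S_1$. By (F1), $x_1$ does not depend on $F'$, so it is the center of $h$.

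For the second assertion, apply Lemma \ref{place} to the fixed field of $G_{F'}$ in $E$, for each $F'$. It shows that the map sending $f$ to the center of $h_f$ is a place. This place induces $\varphi$ because $\varphi(f)=h_f(0)$.
\end{proof}

\section{Algebraicity of the center}\label{algebraicity}

In this section $k$ is a $p$-adic field, $C$ is a smooth, proper, geometrically connected curve over $k$, and $h$ is a Steinberg family over $F=k(C)$.

For $P\in C(\kbar)$, choose a local parameter at $P$ over $k(P)$. The associated tangential base point is a homomorphism $G_{k(P)}\to G_F$, which on Kummer classes sends a function to its leading coefficient at $P$. Pulling back $h$ gives a Steinberg family $h_P$ over $k(P)$. Let $x(P)\in\proj^1(k(P))$ be its center.

\tpoint{Proposition}\label{alg}{\em Either $P\mapsto x(P)$ is constant, or there is a non-constant $x\in F$ such that $\dv h(a)=\dv(x-a)$ for all $a\in\Qbar$.}

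The proof needs four lemmas. Put $n_a(P)=\ord_Ph(a)\in\Z_p$ and $n_\infty(P)=0$.

\tpoint{Lemma}\label{orders}{\em For each $P$, the number $n_a(P)$ is the same for all $a\in\proj^1(\Qbar)$ other than $x(P)$. Consequently
$$d=\sum_{x(P)=a}n_a(P)\in\Z_p$$
does not depend on $a\in\Qbar$.}

\begin{proof}
Take the tame symbol of \eqref{family} at $P$, and apply the $p$-adic valuation $v:J(k)\to\Q_p$. This gives
$$n_b(P)\,v\big(h_P(a)/(b-a)\big)=n_a(P)\,v\big(h_P(b)/(a-b)\big).$$
If $x(P)\neq a,\infty$, choose $b\neq x(P)$ close to $x(P)$ to get $n_a(P)=0$. If $x(P)=\infty$, we get $n_a(P)=n_b(P)$ for all large $b$. The last assertion holds because $\dv h(a)$ has degree $0$.
\end{proof}

Let $C^{\rm an}$ be the Berkovich curve of $C$ over $\C_p$, and let $\cH(\xi)$ be the completed residue field at $\xi$. For $\xi$ of type $2$, the residue field of $\cH(\xi)$ is the function field of a curve whose points are the directions at $\xi$. Given $y\in\cH(\xi)^\times$, divide it by a constant of the same absolute value and reduce. The {\em slope} of $y$ in a direction is minus the order of this reduction there. We recall the following from \cite{BPR} and \cite{CTT}.
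\begin{itemize}
\item[(B1)] For a rational function $g\neq 0$, the function $\log|g|$ is piecewise linear with the slopes just defined. It is locally constant off a skeleton, which is a finite graph with an infinite leg toward each zero and pole. The slopes at each point sum to $0$.
\item[(B2)] Only finitely many points of type $2$ have a residue curve of positive genus.
\item[(B3)] At points of type $2$ and $3$ there is a norm $\|\cdot\|$ on differentials, continuous along paths for each rational differential. On the skeleton of an annulus with coordinate $z$, it satisfies $\|dz/z\|=1$. It follows that $|n|_p\le\|dy/y\|\le1$ for every slope $n$ of $y$.
\end{itemize}

If $g_m$ is a rational function representing $h[R]$ modulo $p^m$th powers, then by (B3) the forms $dg_m/g_m$ converge at all points of type $2$ and $3$. The limit $\omega[R]$ satisfies
$$\|\omega[R]-dg_m/g_m\|\le|p|^m.$$
In particular $\|\omega[R]\|$ is continuous along paths, and it tends to $|\ord_Ph[R]|_p$ along the leg toward $P$. Put $\omega_a=\omega[T-a]$ and $\omega_\infty=0$. If $h$ had a non-constant center $x$, we would have $\omega_a=dx/(x-a)$. So call $\xi$ {\em regular} if $\omega_0$, $\omega_1$ and $\omega_1-\omega_0$ are all non-zero at $\xi$, and in that case put
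$$x_\xi=\omega_1/(\omega_1-\omega_0)\in\cH(\xi).$$

\tpoint{Lemma}\label{dichotomy}{\em At each point $\xi$ of type $2$, exactly one of the following holds.
\begin{enumerate}
\item $\xi$ is regular, $x_\xi\notin\C_p$, and $h(a)\equiv x_\xi-a$ modulo $p^m$th powers in $\cH(\xi)$ for all $a\in\Qbar$ and all $m$. In particular $\omega_a=dx_\xi/(x_\xi-a)$.
\item There is $c\in\proj^1(\Qbar)$ such that the $\omega_a$ with $a\in\proj^1(\Qbar)-\{c\}$ all coincide at $\xi$.
\end{enumerate}}

\begin{proof}
Clearly (2) excludes regularity. Suppose (2) fails. Then there is a finite set $B\subset\proj^1(\Qbar)$ such that, after deleting any one element, $B$ still contains $a,b$ with $\omega_a\ne\omega_b$. We use the notation $k'$, $H$, $u$, $P\to\xi$, $P_\epsilon$ of the appendix. Take $k'$ large enough that $B\subset\proj^1(k')$ and that its residue field has at least three elements. Put $S=\Qbar\cap k'$.

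Fix a non-principal ultrafilter on $\mathbb N$. Let $\Omega$ be the complete valued field of bounded sequences in the maximal unramified extension of $k'$, modulo those tending to $0$ along the ultrafilter. Take a sequence $P_n\to\xi$. For small $\epsilon\in k'$, evaluation at the points $(P_n)_\epsilon$ defines an embedding $j_\epsilon:H\to\Omega$, with $j_\epsilon(y)=j_0(y)+O(\epsilon)$. Let $x_\epsilon\in\proj^1(\Omega)$ be the limit of $x((P_n)_\epsilon)$.

Let $R\in S(T)^\times$ have no zero or pole at $x_0$ or $x_\epsilon$. We claim
\begin{equation}\label{taylor}\log R(x_\epsilon)-\log R(x_0)=\epsilon\,j_0(\omega[R]/du)+O(\epsilon^2),\end{equation}
where $\log p=0$. Indeed, $\log$ is bounded on the maximal unramified extension of $k'$. So if $g_m\in k'(C)$ represents $h[R]$ modulo $p^m$th powers, then $\log R(x(P))=\log g_m(P)+O(p^m)$ along both sequences. Taylor's formula for $g_m$ gives \eqref{taylor} up to $O(p^m)$, with constants independent of $m$.

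Next, $x_\epsilon$ is within $O(\epsilon)$ of $x_0$ in the chordal metric. To see this, fix three integral elements of $S$ with distinct residues. For one of them, say $a$, neither $x_0$ nor $x_\epsilon$ reduces to the residue of $a$. Then $R=1+p^2/(T-a)$ sends both points into $1+p^2\cO_\Omega$, where $\log$ is an isometry, and \eqref{taylor} gives the estimate.

It follows from \eqref{taylor} that $\epsilon\mapsto x_\epsilon$ has a derivative $\Delta$ at $0$, a tangent vector at $x_0$, and that
$$j_0(\omega[R]/du)=(dR/R)(\Delta)$$
for all $R$ with no zero or pole at $x_0$. By the choice of $B$, $\Delta\neq0$. If $x_0\neq0,1,\infty$, then taking $R=T$ and $R=T-1$ shows that $\xi$ is regular and $x_0=j_0(x_\xi)$. In any case, $\Delta\ne0$ implies $x_\epsilon\neq0,1,\infty$ for small $\epsilon\neq0$. Applying the previous conclusion to the sequence $(P_n)_\epsilon$ shows that $\xi$ is regular and $x_\epsilon=j_\epsilon(x_\xi)$. Letting $\epsilon\to0$ gives $x_0=j_0(x_\xi)$.

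The sequence was arbitrary, so $x(P)-x_\xi(P)\to0$ as $P\to\xi$. This holds for every large $k'$, so we may assume that $k'$ contains $a$ and $\mu_{p^m}$. Let $g$ represent $h(a)$ modulo $p^m$th powers. If $x_\xi\ne a$, then $g(P)/(x_\xi(P)-a)$ is a $p^m$th power in $k'(P)$ for $P\to\xi$. By Lemma \ref{app}(1), $g/(x_\xi-a)$ is a $p^m$th power in $H$. For $a=0$ this gives $dx_\xi/x_\xi=\omega_0\ne0$. So $x_\xi$ is not constant, and the argument applies to every $a$.
\end{proof}

Regularity is an open condition along paths. On a compact path of regular points, $x_\xi$ is a uniform limit of rational functions, obtained by approximating $\omega_0$ and $\omega_1$. Hence, wherever it is finite, $\xi\mapsto\log|x_\xi-a|$ is locally the logarithm of the absolute value of a rational function. Its slopes at a point $\xi$ of type $2$ are those of the element $x_\xi-a$ of $\cH(\xi)$. By Lemma \ref{dichotomy}, they agree modulo $p^m$ with the slopes of a representative of $h(a)$.

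For $a\in\Qbar$ and $t\in\Qbar^\times$, let $Z(a,t)$ be the set of regular points $\xi$ of type $2$ at which $(x_\xi-a)/t$ has absolute value $1$ and non-constant reduction. Let $\deg\xi\geq1$ be the degree of this reduction.

\tpoint{Lemma}\label{finite}{\em $Z(a,t)$ is finite.}

\begin{proof}
Let $\lambda=\zeta_p-1$ and $R=1+\lambda^p((T-a)/t)^{p+1}$. Let $g$ represent $h[R]$ modulo $p$th powers, and let $C'$ be the smooth proper curve with function field $\C_p(C)(g^{1/p})$. Take $\xi\in Z(a,t)$ and a point $\xi'$ of $C'^{\rm an}$ above it. By Lemma \ref{dichotomy}, $R(x_\xi)$ has a $p$th root $1+\lambda z$ in $\cH(\xi')$. With $y=(x_\xi-a)/t$, the element $z$ is integral, and the reductions satisfy
$$\bar z^{\,p}-\bar z=\bar y^{\,p+1}.$$
This curve has genus $p(p-1)/2>0$, and $\bar y$ is not constant. By L\"uroth's theorem the residue curve at $\xi'$ has positive genus. Apply (B2) to $C'$.
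\end{proof}

\tpoint{Lemma}\label{degree}{\em $\sum_{\xi\in Z(a,t)}\deg\xi=d$.}

\begin{proof}
After extending $k$ and translating $h$, assume $a=0$. It suffices to prove the equality modulo $p^m$ for each $m$. Let $g$ represent $h(0)$ modulo $p^m$th powers. Let $\Gamma$ be the union of the closed edges and legs of a skeleton on which the slope of $\log|g|$ is not divisible by $p^m$, omitting the points of type $1$. On $\Gamma$ we have $\|\omega_0\|>|p|^m$ by (B3). So
$$\tau=\|\omega_1\|/\|\omega_1-\omega_0\|:\Gamma\to[0,\infty]$$
is continuous. Where $0<\tau<\infty$, the point $\xi$ is regular and $\tau=|x_\xi|$.

The legs of $\Gamma$ lead to the points $P$ with $n_0(P)\not\equiv0$ modulo $p^m$. By Lemma \ref{orders} there are two cases. Either $x(P)=0$ and $n_1(P)=0$, so $\tau\to0$ along the leg; or $x(P)=\infty$ and $n_1(P)=n_0(P)$, so $\tau\to\infty$. Thus the level set $\tau=|t|$ is compact. Near it, $\log\tau$ has non-zero slope along every edge of $\Gamma$. So the level set is finite, consists of points of type $2$, and equals $Z(0,t)\cap\Gamma$.

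Add up the relations (B1) for $g$ over the part of $\Gamma$ where $\tau<|t|$, working modulo $p^m$. The legs contribute $-d$. A point $\xi$ of the level set contributes the sum of the absolute values of the negative slopes of $x_\xi$, which is $\deg\xi$. At a point of $Z(0,t)$ outside $\Gamma$, all slopes of $x_\xi$ are divisible by $p^m$, and so is $\deg\xi$. The congruence follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}]
{\em Case 1: some point of type $2$ is regular.} By Lemma \ref{app}(2), every regular point of type $2$ lies in some $Z(a,t)$. So by Lemma \ref{degree}, $d$ is a positive integer. The same lemma shows that at every regular point of type $2$, all slopes of all the $x_\xi-a$ are at most $d$ in absolute value.

We show that all points of type $2$ and $3$ are regular. Regularity is open along paths, so consider a path of finite length whose points are regular, except perhaps the last. Each function $\log|x_\xi-a|$ is finite at the points of type $2$ and has slopes bounded by $d$, so it is $d$-Lipschitz on the regular part. Hence so is $\log r$, where $r(\xi)=\inf_a|x_\xi-a|$, which is positive at points of type $2$. Thus $r$, $|x_\xi|$ and $|x_\xi-1|$ are bounded above and away from $0$. At a point of type $2$, some $x_\xi-a$ has a slope $n$ with $0<|n|\le d$, so (B3) gives $\|dx_\xi\|\geq r(\xi)/d$. Therefore
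$$\omega_0=\frac{dx_\xi}{x_\xi},\qquad\omega_1=\frac{dx_\xi}{x_\xi-1},\qquad\omega_1-\omega_0=\frac{dx_\xi}{x_\xi(x_\xi-1)}$$
have norms bounded away from $0$, and the last point is regular too.

Along the leg toward $P$, the slopes of $x_\xi-a$ are integers bounded by $d$ which converge $p$-adically to $-n_a(P)$. So $n_a(P)$ is an integer with $|n_a(P)|\le d$. By (F3), $\dv h(a)$ is an ordinary divisor. Its class in $\Pic C_{k(a)}$ is divisible by all powers of $p$. Hence it is torsion, as $\Pic^0C_{k(a)}$ is the product of a finite group and a finitely generated $\Z_p$-module. By (F3), some power of $h(a)$ is a rational function times an element of $\comp{k(a)}$, so $\omega_a$ is a rational differential over $k(a)$. Then $x=\omega_1/(\omega_1-\omega_0)$ lies in $F$ and satisfies $\omega_a=dx/(x-a)$. Comparing residues gives $\dv h(a)=\dv(x-a)$.

{\em Case 2: no point of type $2$ is regular.} Suppose $x(P)\neq x(Q)$. Join $P$ to $Q$ by a path $\gamma$ in a skeleton. Choose a finite extension $k'\supset k(\mu_p)$ such that $G_{k'}$ fixes $\gamma$ pointwise, and an algebraic uniformizer $\varpi$ of $k'$. Choose a coordinate $z$ on $\proj^1$ over $\Qbar\cap k'$ which is very small at $x(P)$ and very large at $x(Q)$. Then
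$$R=(z^3-\varpi)/(z^3-\varpi^2)$$
has no zero or pole in $\proj^1(k')$, and $R(x(P))/R(x(Q))$ is not a $p$th power in $k'$.

Let $\xi\in\gamma$ be of type $2$, and let $c$ be as in Lemma \ref{dichotomy}(2). If $\omega_c$ differs from the other $\omega_a$, then $c$ is determined by $\xi$, so it is fixed by $G_{k'}$ and is not a zero or pole of $R$. In either case $\omega[R]=0$ at $\xi$, because $\dv R$ has degree $0$. Let $g\in k'(C)$ represent $h[R]$ modulo $p$th powers. By Lemma \ref{app}(3), $g$ is a $p$th power in $\cH(\xi)$. By Lemma \ref{orders}, we may take $g$ to be a unit at $P$ and $Q$.

Thus the $\mu_p$-cover $w^p=g$ has $p$ points over $P$, over $Q$, and over every point of type $2$ of $\gamma$. It then has $p$ points over every point of $\gamma$, since this number is constant on the open edges of a suitable skeleton. So the preimage of $\gamma$ consists of $p$ disjoint paths, permuted by $G_{k'}$. They identify the fibers over $P$ and $Q$ as $\mu_p$-torsors over $k'$. These torsors have classes $R(x(P))$ and $R(x(Q))$, a contradiction.
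\end{proof}

\section{Birational $2$-nilpotent conjectures for function fields}\label{functionfields}

Let $k_0$ be sub-$p$-adic, let $C$ be a smooth, proper, geometrically connected curve over $k_0$, and put $F=k_0(C)$. Let $\varphi:E^\times\to J(F)$ be a Steinberg map, where $E=E_0\Qbar$ and $E_0$ is a finitely generated field fixed by $G_F$.

The values of $\varphi$ modulo $p^m$th powers, and the Steinberg relations among them, are countably many data. So $C$ and $\varphi$ are defined over a countable subfield $k_1$ of $k_0$. We take $k_1$ algebraically closed in $k_0$, and large enough that $k_1(C)$ contains any finitely many given elements of $F$. The field $k_1$ embeds in a $p$-adic field $k_2$: view its elements as rational functions on a variety over $\Q_p$, and evaluate at a closed point outside countably many divisors. For $P\in C(\kbar_2)$, pulling $\varphi$ back to $k_2(C)$ and then to $k_2(P)$ gives, by Proposition \ref{local}, a place $\rho_P$ of $E$. If $h_f$ has a center $x\in k_1(C)$, then $\rho_P(f)=x(P)$.

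\tpoint{Proposition}\label{descent}{\em For $f\in E_0$, either $P\mapsto\rho_P(f)$ is constant, or $h_f$ has a center in $k_1(C)-k_1$.}

\begin{proof}
Suppose the function is not constant, and let $x\in k_2(C)$ be given by Proposition \ref{alg}. The divisors of $x$ and $x-1$ are defined over $k_1$, so they are the divisors of functions $g_0,g_1\in k_1(C)$. Write $x=c_0g_0$ and $x-1=c_1g_1$ with $c_i\in k_2$. Up to scaling, $c_0g_0-c_1g_1=1$ is the only linear relation among $1,g_0,g_1$, so it is defined over $k_1$. Hence $x\in k_1(C)$.

By (F3), $h_f(a)=\gamma_a(x-a)$ with $\gamma_a\in\comp{k_1(a)}$. Choose $b\in\Q-\{a\}$ such that $x-b$ has a simple zero. The tame symbol of \eqref{family} at that zero is $\gamma_a^{\pm1}$. So $\gamma_a=1$ by (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to treat $k=k_0(C)$ as above. Let $s$ be a section which lifts, and let $\varphi=\varphi_s$. Choose $u\in k-k_0$, and let $E_0\subset K$ be a finitely generated field containing $u$. Take $k_1$ with $u\in k_1(C)$. By Proposition \ref{descent}, for each $f\in E_0$ there is $\rho(f)\in\proj^1(k_2(C))$ with $\rho_P(f)=\rho(f)(P)$ for all $P$. Since each $\rho_P$ is a place, so is $\rho$. Also $\rho(u)=u$.

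Let $f$ be a unit of $\rho$. At least one of $\rho(f)$ and $\rho(uf)$ is non-constant. By Proposition \ref{descent}, that element lies in $k$ and equals the corresponding value of $\varphi$. Since $\varphi(u)=u$, we get $\rho(f)\in k$ and $\varphi(f)=\rho(f)$. Thus $\varphi$ is induced on $E_0$ by a place with values in $k$.

By the uniqueness of inducing places, these glue to a place $K\to k\cup\{\infty\}$ which is the identity on $k$. The same argument applies over each finite extension of $k$, and the places glue again to one of $K\kbar$ inducing $\varphi_s$. Apply Proposition \ref{kummer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
By Theorem \ref{main}, a section $s$ which lifts lies over a unique $x\in X(k)$. For a local parameter $t$ at $x$, the element $\varphi_s(t)$ depends only on the cotangent vector of $t$. This defines an element of $X(k)^\wedge$, which determines $\varphi_s$ and hence the class of $s$. Twisting $s$ by a cocycle with values in the inertia group $\Z_p(1)$ multiplies $\varphi_s(t)$ by an arbitrary element of $\comp{k}$, so every element of $X(k)^\wedge$ occurs.
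\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
An embedding induces an open homomorphism which lifts. Conversely, given such a homomorphism, let $s:G_L\to\Pi_2(K/k)$ be its composite with $G_L\to\Pi_2(L/k)$. By Proposition \ref{steinberg}, $\varphi=\varphi_s$ is a Steinberg map over $L$.

Let $f\in K-k$. The Kummer characters of $f/(f-1)$ and $(f-2)/(f-3)$ are non-zero on $\pi^{\ab}$, hence on every open subgroup of $\pi^{\ab}$. So $h_f(0)/h_f(1)$ and $h_f(2)/h_f(3)$ do not lie in $\comp{k}$. By (F3), each has non-zero order along some prime divisor of a smooth proper model of $L$. Write $L=k_0(C)$, with $k\subset k_0$, so that both divisorial valuations are trivial on $k_0$. To do this, take for $k_0$ the algebraic closure in $L$ of $k(t_1,\dots,t_{n-1})$, where $n$ is the transcendence degree of $L/k$ and the $t_i$ restrict to a transcendence basis on both divisors.

If $P\mapsto\rho_P(f)$ were constant, its value would avoid $\{0,1\}$ or $\{2,3\}$, and Lemma \ref{orders} would make one of the two ratios have trivial divisor on $C$. So by Proposition \ref{descent}, $h_f$ has a center $\iota(f)\in L-k$. For $f\in k$, the center is $\iota(f)=f$.

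Given $f,g\in K$, fix one presentation $L=k_0(C)$, and take $E_0=\Q(f,g)$ and $k_1$ large. The places $\rho_P$ send $f$, $g$, $f+g$ and $fg$ to the values at $P$ of their centers. So $\iota$ is a $k$-embedding, and $\varphi=\iota$ on $K^\times$. Repeating the argument over finite extensions of $k$ gives $\varphi=\iota\otimes\kbar$ on $(K\kbar)^\times$. By Proposition \ref{kummer}, $s$ is conjugate to the homomorphism induced by $\iota$. Finally $\iota$ is unique, because $\iota(f)$ must be the center of $h_f$.
\end{proof}

\epoint{Remark}\label{remarks} The lifting condition in Theorem \ref{main} is needed. Conjugacy classes of sections of $\Pi_2(k(T)/k)$ form a torsor under an abelian group. If $s_0,s_1,s_\infty$ lie over $0,1,\infty$, then for $s_0+s_1-s_\infty$ the value $h_T(a)$ is a constant times $a(a-1)$ for $a\neq 0,1$. This family has no center.

In the other direction, let $k$ be as in Theorem \ref{main} and let $s$ be a section of \eqref{full}, with fixed field $M$. The theorem applies to every finite extension of $K$ in $M$, and by uniqueness the resulting valuations define a rational valuation of $M$. This extends uniquely to $M\kbar$, which is algebraically closed. So $s$ lies in a decomposition group of a rational valuation of $K$.

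\appendix
\section{The complete field at a point of type $2$}

We prove the facts about complete discretely valued fields used in \S\ref{algebraicity}. The arguments are standard.

Let $C$ be a smooth proper curve over a $p$-adic field $k$, and let $\xi$ be a point of type $2$ of $C^{\rm an}$. Let $k'\supset k(\mu_p)$ be a sufficiently large finite extension, with uniformizer $\varpi$. By semistable reduction, $\xi$ is the Shilov point of an affinoid in $C_{k'}$ which has a smooth affine formal model $\mathfrak U$, with geometrically irreducible special fiber and an \'etale coordinate $u$. Let $H\subset\cH(\xi)$ be the completion of $k'(C)$. It is discretely valued with uniformizer $\varpi$, and its residue field $\kappa$ is the function field of the special fiber.

Consider points $P$ of $\mathfrak U$ over the integers of finite unramified extensions of $k'$. Write $P\to\xi$ if the reduction of $P$ leaves every finite set. For $y\in H$, approximation by rational functions defines $y(P)$ up to an error which tends to $0$ as $P\to\xi$. For $\epsilon\in\varpi\cO_{k'}$, let $P_\epsilon$ be the point with the same reduction as $P$ and with $u(P_\epsilon)=u(P)+\epsilon$. It has the same field of definition $k'(P)$.

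\tpoint{Lemma}\label{app}{\em
\begin{enumerate}
\item Suppose $\mu_{p^m}\subset k'$. If $y\in H^\times$ and $y(P)$ is a $p^m$th power in $k'(P)$ for $P\to\xi$, then $y$ is a $p^m$th power in $H$.
\item If $y\in H-k'$, there are $a,t\in\Qbar\cap k'$ such that $(y-a)/t$ is a unit with non-constant reduction.
\item If $y\in\comp{H}$ and $dy/y=0$, then $y\in\comp{k'}$.
\end{enumerate}}

\begin{proof}
(1) Since $\mu_{p^m}\subset k'$, extracting one $p$th root at a time reduces us to $m=1$. The valuation of $y$ is divisible by $p$, so assume $y$ is a unit. Let $N$ be as in \S\ref{padic}, for the field $k'$. If $y$ is not a $p$th power, then after multiplying by a $p$th power it has one of the following forms, with $f$ a unit:
\begin{itemize}
\item $y=1+\varpi^if$, with $0<i<N$ and $p\nmid i$;
\item $y=f$ (put $i=0$), or $y=1+\varpi^if$ with $0<i<N$ and $p\mid i$, where in both cases $\bar f\notin\kappa^p$;
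\item $y=1+(\zeta_p-1)^pf$, where $z^p-z=\bar f$ has no solution in $\kappa$.
\end{itemize}
In the first case $y(P)$ is not a $p$th power for $P\to\xi$. In the second, $d\bar f\neq0$, so $y(P_\varpi)/y(P)-1$ has valuation $i+1$ for $P\to\xi$. As $i+1<N$ is prime to $p$, this ratio is not a $p$th power. In the third, Chebotarev's theorem gives infinitely many closed points of the special fiber at which $z^p-z=\bar f$ has no solution. At their lifts $P$ of the same degree, $y(P)$ is not a $p$th power. Each case contradicts the hypothesis.

(2) As long as the leading term of $y$ has constant reduction, subtract an element of $k'$ to increase the valuation. The process stops because $k'$ is complete and $y\notin k'$. Finally, $\Qbar\cap k'$ is dense in $k'$.

(3) Dividing by an element of $\varpi^{\Z_p}$, assume $y$ has valuation $0$. By (B3), the image of $y$ in $\comp{\kappa}$ has trivial divisor. This image is therefore trivial, since the divisor class group of $\kappa$ is finitely generated and its non-zero constants form a finite group of order prime to $p$. The group $\kappa^\times$ has no $p$-torsion and $1+\varpi\cO_H$ is $p$-adically complete, so $y\in1+\varpi\cO_H$. If $y\notin k'$, then by (2) some $y-a$ has a non-zero slope, and $dy\ne0$ by (B3).
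\end{proof}

}

\begin{thebibliography}{NSW08}

\bibitem[BPR13]{BPR} M. Baker, S. Payne, and J. Rabinoff, {\em On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem[BT10]{BT} F. Bogomolov and Y. Tschinkel, {\em Introduction to birational anabelian geometry}, arXiv:1011.0883.

\bibitem[Bre24]{Bresciani} G. Bresciani, {\em On the birational section conjecture with strong birationality assumptions}, Invent. Math. 235 (2024), 129--150.

\bibitem[CTT16]{CTT} A. Cohen, M. Temkin, and D. Trushin, {\em Morphisms of Berkovich curves and the different function}, Adv. Math. 303 (2016), 800--858.

\bibitem[CP09]{CP} S. Corry and F. Pop, {\em The pro-$p$ Hom-form of the birational anabelian conjecture}, J. Reine Angew. Math. 628 (2009), 121--127.

\bibitem[Dal10]{Dalawat} C. S. Dalawat, {\em Further remarks on local discriminants}, J. Ramanujan Math. Soc. 25 (2010), 393--417.

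\bibitem[Ell00]{Ellenberg} J. Ellenberg, {\em $2$-nilpotent quotients of fundamental groups of curves}, preprint, 2000.

\bibitem[Hos10]{Hoshi} Y. Hoshi, {\em Existence of nongeometric pro-$p$ Galois sections of hyperbolic curves}, Publ. Res. Inst. Math. Sci. 46 (2010), 829--848.

\bibitem[Koe05]{Koenigsmann} J. Koenigsmann, {\em On the `section conjecture' in anabelian geometry}, J. Reine Angew. Math. 588 (2005), 221--235.

\bibitem[KS15]{KS} J. Koenigsmann and K. Strommen, {\em Recovering $p$-adic valuations from pro-$p$ Galois groups}, arXiv:1506.05956.

\bibitem[Mil71]{Milnor} J. Milnor, {\em Introduction to algebraic $K$-theory}, Ann. of Math. Stud. 72, Princeton, 1971.

\bibitem[Moc99]{Mochizuki} S. Mochizuki, {\em The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt, and K. Wingberg, {\em Cohomology of number fields}, 2nd ed., Springer, 2008.

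\bibitem[Ope26a]{OAIbp} OpenAI, {\em The Bogomolov--Pop reconstruction theorem}, preprint, 2026, github.com/openai/math.

\bibitem[Ope26b]{OAIsection} OpenAI, {\em The $p$-adic section conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Pop10]{Pop10} F. Pop, {\em On the birational $p$-adic section conjecture}, Compos. Math. 146 (2010), 621--637.

\bibitem[Pop17]{Pop17} F. Pop, {\em The $\Z/p$ metabelian birational $p$-adic section conjecture for varieties}, Compos. Math. 153 (2017), 1433--1445.

\bibitem[Pop26]{Pop26} F. Pop, {\em Generalizations and minimalistic refinements of the $t$-birational section conjecture}, arXiv:2604.26131.

\bibitem[Pst26]{Pstragowski} P. Pstr\k{a}gowski, {\em The elementary type conjecture is true}, arXiv:2612.34634.

\bibitem[Sa\"i23]{Saidi} M. Sa\"idi, {\em Further examples of non-geometric sections of arithmetic fundamental groups}, Publ. Res. Inst. Math. Sci. 59 (2023), 571--586.

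\bibitem[ST19]{ST} M. Sa\"idi and M. Tyler, {\em On the birational section conjecture over finitely generated fields}, arXiv:1909.12099.

\bibitem[Ser79]{Serre} J.-P. Serre, {\em Local fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem[Sti13]{Stix} J. Stix, {\em Birational $p$-adic Galois sections in higher dimensions}, Israel J. Math. 198 (2013), 49--61.

\bibitem[Wic12]{Wickelgren3} K. Wickelgren, {\em On $3$-nilpotent obstructions to $\pi_1$ sections for $\proj^1_{\Q}-\{0,1,\infty\}$}, in The arithmetic of fundamental groups (PIA 2010), Springer, 2012.

\bibitem[Wic14]{Wickelgren} K. Wickelgren, {\em $2$-nilpotent real section conjecture}, Math. Ann. 358 (2014), 361--387; arXiv:1006.0265.

\end{thebibliography}

\end{document}
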